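\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\mP}{\mathbb{P}}
\newcommand{\e}{\epsilon}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\ce}[1]{\lceil #1\rceil}

\title{\bf Small dense subgraphs of large girth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a real $d>2$ and integers $m,g$, let $\cF_{d,m,g}$ be the family of graphs with at most $m$ vertices, average degree at least $d$ and girth greater than $g$. We prove that $ex(n,\cF_{d,m,g})=O(n^{2-\frac2d+\e(m)})$, where $\e(m)\to0$ as $m\to\infty$ for fixed $d$ and $g$. We also prove that every $n$-vertex graph with average degree $D\geq C\log n$, where $C=C(d,g)$, has a subgraph with average degree at least $d$, girth greater than $g$ and at most $(1+nD^{-\frac{d}{d-2}})(\log n)^{C}$ vertices. Both exponents are best possible even with no condition on the girth. Thus the conjectures of Verstra\"ete and of Feige and Wagner, proved by Janzer, Sudakov and Tomon, remain true for subgraphs of arbitrarily large girth. In $K_{s,s}$-free graphs we obtain the same exponents for induced subgraphs.
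\end{abstract}

\section{Introduction}

All graphs are finite and simple, and logarithms are natural. We write $n(H)$, $e(H)$ and $d(H)$ for the order, the number of edges and the average degree of a graph $H$. Its girth is the length of a shortest cycle. For a family $\cF$ of graphs, $ex(n,\cF)$ is the largest size of an $n$-vertex graph with no subgraph in $\cF$. When $\cF$ has a bipartite member, the main general lower bound on $ex(n,\cF)$ is the probabilistic bound of Erd\H{o}s and R\'enyi, which sees only the densities of the forbidden graphs and of their subgraphs. A basic problem is to decide when it is close to the truth. See \cite{FS} for a survey.

Throughout the paper $d>2$ is a fixed real and
$$\beta=\frac{d}{d-2}.$$
Let $\cF_{d,m}$ consist of the graphs $H$ with $d(H)\geq d$ and $n(H)\leq m$. The Erd\H{o}s--R\'enyi bound gives $ex(n,\cF_{d,m})=\Omega(n^{2-2/d})$. Verstra\"ete asked whether this exponent is correct in the limit as $m\to\infty$, and Jiang and Newman \cite{JN} showed that it is when $d$ is an integer. Feige and Wagner \cite{FW} made a corresponding conjecture for sparser host graphs. Janzer, Sudakov and Tomon settled both problems.

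\begin{theorem}[\cite{JST}] \label{JST-theorem}
{\rm (a)} For every $\e>0$ there is an $m$ with $ex(n,\cF_{d,m})=O(n^{2-\frac2d+\e})$.

{\rm (b)} There is a constant $C=C(d)$ such that, for $C\leq D\leq n^{1/\beta}$, every $n$-vertex graph with average degree at least $D$ has a subgraph $H$ with $d(H)\geq d$ and $n(H)\leq nD^{-\beta}(\log D)^C$.
\end{theorem}

Random graphs show that $\Omega(nD^{-\beta})$ vertices are needed in (b), see \cite{JST}. It is natural to ask what else can be required of the subgraph without changing the exponents. In (a) one can require minimum degree $d$ when $d$ is an integer. This is due to Jiang and Newman \cite{JN} for even $d$, to Janzer \cite{J-three} for $d=3$, and to Hunter, Janzer, Janzer and Sudakov \cite{HJJS} in the remaining cases. The last paper also proves a minimum degree form of (b) for even $d$. Janzer \cite{J-blowup,J-three} obtained $d$-regular subgraphs in (a) when $d$ is even or $d=3$.

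The subgraphs in these works are assembled from complete bipartite graphs, from products with an edge, or from many copies of a graph glued along one common set of vertices. The proofs do not exclude short cycles, and often depend on them. On the other hand, there is a long line of work on dense subgraphs of large girth, which began with Thomassen's conjecture \cite{Thomassen} that large average degree forces such a subgraph. K\"uhn and Osthus \cite{KO} proved this for girth six, and McCarty \cite{McCarty} proved an induced analogue for girth six. For every girth, it suffices that the average degree grows slowly with the maximum degree \cite{DKMR}. These results do not address the order of the subgraph. Let
$$\cF_{d,m,g}=\{H\in\cF_{d,m}: H \text{ has girth greater than } g\}.$$

\begin{question} \label{main-question}
Do the exponents in Theorem \ref{JST-theorem} remain correct if the subgraph must have girth greater than $g$?
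\end{question}

One cannot answer this by first passing to a subgraph of large girth, since such a subgraph has only $n^{1+O(1/g)}$ edges. By a theorem of F\"uredi \cite{Furedi} and of Alon, Krivelevich and Sudakov \cite{AKS}, a bipartite graph with all degrees at most $t$ on one side has Tur\'an number $O(n^{2-1/t})$. For large $m$ this gives $ex(n,\cF_{d,m,g})=O(n^{2-1/t})$ with $t=\fl{d/2}+1$. For $d=4$, for instance, the exponent is $5/3$ rather than $3/2$.

Our main result, Theorem \ref{main}, shows that the answer to Question \ref{main-question} is yes, for every real $d>2$ and every $g$. It implies that
$$ex(n,\cF_{d,m,g})=O(n^{2-\frac2d+\e})$$
when $m$ is large in terms of $d,g,\e$. It also implies that every $n$-vertex graph with average degree $D\geq 2^{Cg}\log n$, where $C=C(d)$, contains a member of $\cF_{d,m,g}$ with
$$m\leq(\log n)^{Cg}\,(1+nD^{-\beta}).$$
If $D\geq n^\e$ and we allow a factor $n^\e$ in the order, then the subgraph can have bounded maximum degree and girth $\Omega(\log n)$. In Theorem \ref{induced} we obtain the same exponents for induced subgraphs of $K_{s,s}$-free graphs. All these results concern the average degree. We have not been able to prove their analogues for minimum degree $d$.

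\section{Overview}

We glue together copies of a tree in which the number of edges is slightly more than $d/2$ times the number of internal vertices. If the copies meet only in leaves, and each leaf is used many times on average, then their union has average degree at least $d$. To avoid short cycles we need a lot of freedom in choosing the leaves of each copy.

We start with a caterpillar $T$ and $r$ random copies of it in a regular host graph. When $r$ is a little larger than $nD^{-\beta}$, the unordered set of their leaves carries too little information to identify them. We deduce that for some subtree $T_I$ of $T$, the leaves of $r$ random copies of $T_I$ are fairly likely to form a \emph{rich} set. This means that they support many further copies of $T_I$, whose internal vertices can avoid any given small set. If there were no such subtree, then we could recover almost all of the random copies from their leaves, one internal vertex at a time.

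The leaves of a random tree are independent once its internal vertices are fixed. So we can replace each leaf by a pool of $K$ independent samples, and a random choice of one vertex from each pool is still fairly likely to be rich. We now build the subgraph greedily. At each step we make a fresh random choice from the pools. Few of the chosen vertices are close to each other in the graph built so far, so by richness we can add a copy of $T_I$ without closing a short cycle.

Several ingredients have earlier sources. The caterpillars are a variant of those of Bukh and Conlon \cite{BC}. Janzer, Sudakov and Tomon \cite{JST} applied such trees to Theorem \ref{JST-theorem} and counted them by their unordered leaf sets. Passing to a subtree that has many copies on the same leaves is a common step in work on rational exponents, see for example \cite{CJ}. A bound on the probability of predicting one random tree from its leaves appears in \cite{LD}. When the tree is a star and $r=1$, the use of pools amounts to dependent random choice \cite{AKS}.

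\section{Richness} \label{rich-section}

Let $a\geq2$ be an integer and let $\rho=\frac d2(1+\frac1a)$. Let $T$ be the tree obtained from a path $x_1\cdots x_a$ by attaching pendant vertices so that $x_i$ has degree $1+\fl{\rho i}-\fl{\rho(i-1)}$. This degree is at least $2$, since $\rho>1$. An \emph{interval} is a nonempty set $I=\{i,i+1,\ldots,i'\}\subseteq[a]$. There are at most $a^2$ intervals. Let $T_I$ be the subtree formed by the edges that meet $\{x_i,\ldots,x_{i'}\}$. We call this set the \emph{spine} of $T_I$. The other vertices of $T_I$ are its leaves. They include $x_{i-1}$ and $x_{i'+1}$, when these exist. Summing degrees along the spine gives
\begin{equation} \label{balanced}
e(T_I)=\fl{\rho i'}-\fl{\rho(i-1)}+1>\rho|I|.
\end{equation}
We write
$$v=n(T)=\fl{\rho a}+2,\qquad q=v-a,\qquad u=2a^3v^2.$$
Thus $T$ has $q$ leaves. We have $v\leq2da$, $v-2\geq da/2$ and $2q\leq(d-2)a+d+4$. Hence, with $c_0=\beta(d+4)/(d-2)$,
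\begin{equation} \label{ratios}
\frac vq\leq\beta\qquad\text{and}\qquad\frac{v-2}{q}\geq\beta-\frac{c_0}{a}.
\end{equation}

In this section and the next, $G$ is a $\delta$-regular graph on $n$ vertices, with $\delta\geq1$. To treat ordinary and induced subgraphs together, we suppose that $V(G)$ carries a symmetric and reflexive relation, called \emph{conflict}. We assume that it is \emph{$\gamma$-sparse}: for all vertices $x,y$, possibly equal, at most $\gamma\delta^2$ pairs in $N(x)\times N(y)$ conflict. Taking $x=y$ shows that $\gamma\geq1/\delta$. Until Section \ref{induced-section}, the reader may take conflict to mean equality and $\gamma=1/\delta$.

A homomorphism from a tree $F$ to $G$ is \emph{proper} if no two distinct nonadjacent vertices of $F$ have conflicting images. Proper homomorphisms are injective, and their restrictions to subtrees are proper. By a \emph{copy} of $F$ we mean the image of a proper homomorphism.

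There are exactly $n\delta^{e(F)}$ homomorphisms from $F$ to $G$. A uniformly random one can be generated by mapping any one vertex uniformly and then working outwards, each time choosing a uniform neighbor. In particular its restriction to any subtree is uniform. Two nonadjacent vertices of $F$ have conflicting images with probability at most $\gamma$, as we see by first exposing the interior of the path between them.

\begin{definition}
Let $k,w$ be positive integers and $I$ an interval. A set $R\subseteq V(G)$ is \emph{$(I,k,w)$-rich} if for every $W\subseteq V(G)$ with $|W|\leq w$ there are $k$ vertex disjoint copies of $T_I$ whose leaves lie in $R$ and whose spines avoid $W$.
\end{definition}

Every superset of an $(I,k,w)$-rich set is $(I,k,w)$-rich. Given $k$, we put $r=uk$ and let $\phi_1,\ldots,\phi_r$ be independent uniform homomorphisms from $T$ to $G$. For each interval $I$, let
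$$R_I=\{\phi_j(y): j\in[r],\ y\text{ is a leaf of }T_I\}.$$

\begin{lemma} \label{rich}
Let $L\geq1$, and suppose that every subgraph of $G$ on at most $rv$ vertices has average degree at most $L$. Suppose also that $w\geq r$,
\begin{equation} \label{rich-conditions}
uv^2\left(\gamma+\frac rn\right)\leq\frac14\qquad\text{and}\qquad
\left(\frac nr\right)^q\left(\frac{24a^3Lw}{r}\right)^v\leq\delta^{v-2}.
\end{equation}
Then there is an interval $I$ such that $R_I$ is $(I,k,w)$-rich with probability at least $\frac1{2a^2}$.
\end{lemma}

\begin{proof}
Note that $r\leq n$. Call $j\in[r]$ \emph{clean} if $\phi_j$ is proper and its image is disjoint from the images of all the other maps. A given $j$ fails to be clean with probability at most $v^2(\gamma+r/n)$. By \eqref{rich-conditions} the expected number of such indices is at most $k/4$, so with probability at least $3/4$ there are at most $k$ of them. Let $\cB$ be the event that at most $k$ indices are not clean and that, for every $I$, the set $R_I$ is not $(I,k,w)$-rich. It suffices to show that $\mP(\cB)\leq1/4$.

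Before sampling, we make the following choices for every interval $I$ and every set $Q\subseteq V(G)$ that is not $(I,k,w)$-rich. Fix a set $W_I(Q)$ of size at most $w$ that witnesses this. Fix a maximal family of vertex disjoint copies of $T_I$ with leaves in $Q$ and spines avoiding $W_I(Q)$, and let $S_I(Q)$ be the set of vertices that it covers. Then $|S_I(Q)|\leq kv$, and by maximality
\begin{equation} \label{hitting}
\text{every copy of $T_I$ with leaves in $Q$ meets $S_I(Q)$ or has a spine vertex in $W_I(Q)$.}
\end{equation}

Suppose that $\cB$ holds. We define sets $Z_0\subseteq Z_1\subseteq\cdots\subseteq Z_a$ of pairs in $V(G)\times V(T)$. Let
$$Z_0=\{(\phi_j(y),y): j\text{ is clean and $y$ is a leaf of }T\}.$$
Given $Z_t$, let $Q_{I,t}$ be the set of all $z$ such that $(z,y)\in Z_t$ for some leaf $y$ of $T_I$. Every pair that we use has the form $(\phi_j(y),y)$, so $Q_{I,t}\subseteq R_I$. Hence $Q_{I,t}$ is not $(I,k,w)$-rich. Put $W_t=\bigcup_IW_I(Q_{I,t})$, $S_t=\bigcup_IS_I(Q_{I,t})$ and
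$$Z_{t+1}=Z_t\cup\{(\phi_j(x_i),x_i): j\text{ is clean},\ i\in[a],\ \phi_j(x_i)\in W_t\}.$$
The set $W_t$ is determined by $Z_t$, and $|W_t|\leq a^2w$ and $|S_t|\leq a^2kv$. Let $J$ be the set of clean indices $j$ such that $(\phi_j(y),y)\in Z_a$ for all $y\in V(T)$.

\medskip
{\bf Claim 1.} If $\cB$ holds, then $|J|\geq(1-1/v)r$.

\medskip
{\it Proof of Claim 1.} The clean maps have disjoint images, so at most $a^3kv$ of them meet $S_0\cup\cdots\cup S_{a-1}$. Let $j$ be any other clean index, and let $0\leq t<a$. Suppose that the set of $i\in[a]$ with $(\phi_j(x_i),x_i)\notin Z_t$ is nonempty, and let $I$ be a maximal interval contained in it. Each leaf $y$ of $T_I$ is either a leaf of $T$ or a vertex $x_i$ with $i$ just outside $I$. In both cases $(\phi_j(y),y)\in Z_t$. So $\phi_j(T_I)$ is a copy of $T_I$ with leaves in $Q_{I,t}$, and it avoids $S_t$. By \eqref{hitting}, $\phi_j(x_i)\in W_t$ for some $i\in I$. Thus each step adds a missing pair of $\phi_j$ until none is left, and $j\in J$. It follows that $r-|J|\leq k+a^3kv\leq r/v$. \hfill$\diamond$

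\medskip
Let $\cZ$ be the set of values taken by $Z_a$ on the event $\cB$.

\medskip
{\bf Claim 2.} We have $|\cZ|\leq(3n/r)^{rq}\,(3a^3w/r)^{ra}$.

\medskip
{\it Proof of Claim 2.} For $1\leq p\leq N$, a set of size $N$ has at most $(3N/p)^p$ subsets of size at most $p$. The set $Z_0$ consists of at most $rq$ out of $nq$ possible pairs, which accounts for the first factor. Fix an ordering of $V(G)$. Record a pair $(z,x_i)\in Z_{t+1}\setminus Z_t$ by the triple $(t,h,i)$, where $z$ is the $h$th element of $W_t$. We record at most $ra$ out of $a^4w$ possible triples, which accounts for the second factor. Since $Z_t$ determines $W_t$, the set $Z_0$ and the recorded triples determine $Z_1,\ldots,Z_a$ in turn. \hfill$\diamond$

\medskip
{\bf Claim 3.} Fix $Z\in\cZ$ and $J\subseteq[r]$. There are at most $r^{|J|}(2L)^{rv}$ families $(\psi_j)_{j\in J}$ of injective homomorphisms from $T$ to $G$ that have disjoint images and satisfy $(\psi_j(y),y)\in Z$ for all $j\in J$ and $y\in V(T)$.

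\medskip
{\it Proof of Claim 3.} The pairs in $Z$ have distinct first coordinates. So we may regard $Z$ as a set $U$ of at most $rv$ vertices, each labeled by a vertex of $T$, with each label used at most $r$ times. There are at most $r^{|J|}$ choices for $(\psi_j(x_1))_{j\in J}$. Root $T$ at $x_1$. Whenever $y'$ is the parent of $y$, let $\psi_j(y)$ point to $\psi_j(y')$, and let all other vertices of $U$ point nowhere. The pointers determine the rest of the family, because $\psi_j(y)$ is the only vertex with label $y$ that points to $\psi_j(y')$. By the AM-GM inequality, the number of ways to choose the pointers is at most
$$\prod_{z\in U}\bigl(1+\deg_{G[U]}(z)\bigr)\leq(1+L)^{|U|}\leq(2L)^{rv},$$
as required. \hfill$\diamond$

\medskip
For a fixed $J$ and a fixed family $(\psi_j)_{j\in J}$, the probability that $\phi_j=\psi_j$ for all $j\in J$ is $(n\delta^{v-1})^{-|J|}$. If $|J|\geq(1-1/v)r$, then $r\leq n$ gives
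$$r^{|J|}(n\delta^{v-1})^{-|J|}\leq\delta^{-(v-2)r}.$$
We take a union bound over $Z\in\cZ$, over the at most $2^r$ sets $J$ allowed by Claim 1, and over the families in Claim 3. Since $q+a=v$, we obtain
$$\mP(\cB)^{1/r}\leq2\left(\frac{3n}{r}\right)^q\left(\frac{3a^3w}{r}\right)^a\frac{(2L)^v}{\delta^{v-2}}
\leq2\left(\frac nr\right)^q\left(\frac{6a^3Lw}{r}\right)^v\frac{1}{\delta^{v-2}}.$$
By \eqref{rich-conditions} the right side is at most $2\cdot4^{-v}\leq1/4$.
\end{proof}

\section{Regular case}

We keep the notation of Section \ref{rich-section}. The subgraphs that we build have the following form.

\begin{definition}
A \emph{$\lambda$-bundle} is a union of $b\geq1$ copies of one tree $T_I$ such that every spine vertex belongs to just one of the copies, and the copies have at most $b/\lambda$ distinct leaves altogether.
\end{definition}

\begin{lemma} \label{bundle-degree}
If $H$ is a $\lambda$-bundle and $\lambda\geq a$, then $d(H)\geq d$.
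\end{lemma}

\begin{proof}
Every edge of a copy meets its spine, so the copies are edge disjoint. By \eqref{balanced}, $e(H)\geq\rho|I|b$. Also $n(H)\leq|I|b+b/a\leq(1+\frac1a)|I|b$. The result follows from the choice of $\rho$.
\end{proof}

The next lemma turns rich sets into a bundle of large girth.

\begin{lemma} \label{build}
Let $g\geq3$ and $\lambda\geq a$ be integers, and put
\begin{equation} \label{parameters}
\Delta=32a^2\lambda uv^2,\qquad K=64a^2uv\Delta^g,\qquad w=2a\lambda Krv.
\end{equation}
Suppose that $R_I$ is $(I,k,w)$-rich with probability at least $\frac1{2a^2}$, and that
\begin{equation} \label{few-repeats}
8a^2uv^2K\left(\gamma+\frac rn\right)\leq1.
\end{equation}
Then $G$ contains a $\lambda$-bundle with girth greater than $g$, maximum degree at most $\Delta$ and order at most $w$.
\end{lemma}

\begin{proof}
Expose $\phi_1,\ldots,\phi_r$ on the spine of $T_I$ only. Form an array with one row for each pair $(j,y)$, where $j\in[r]$ and $y$ is a leaf of $T_I$. Fill this row with $K$ independent uniform neighbors of $\phi_j(y')$, where $y'$ is the neighbor of $y$ in $T_I$. There are at most $rv$ rows. Now choose one entry from each row, uniformly and independently, and let $R$ be the set of vertices in the chosen entries. Then $R$ has the same distribution as $R_I$.

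Call an entry \emph{repeated} if its vertex also occurs in another entry. Two entries with the same $j$ agree with probability at most $1/\delta\leq\gamma$. Two entries with different $j$ agree with probability $1/n$. So the expected number of chosen entries that are repeated is at most $rv\cdot Kv(\gamma+r/n)$, which is at most $k/(8a^2)$ by \eqref{few-repeats}. This number is therefore at least $k/2$ with probability at most $1/(4a^2)$. By averaging, we can fix the array so that, over the random choice of entries,
\begin{equation} \label{good-array}
\mP\bigl(R\text{ is $(I,k,w)$-rich and fewer than $k/2$ chosen entries are repeated}\bigr)\geq\frac1{4a^2}.
\end{equation}
Let $A$ be the set of vertices that occur in the array, and $P$ the set of those that occur exactly once. Then $|A|\leq Krv$. A given vertex of $P$ lies in $R$ with probability $1/K$, and two given vertices of $P$ both do so with probability at most $1/K^2$.

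Let $b_0=\lambda Krv$. Take a largest family of at most $b_0$ copies of $T_I$ such that all leaves lie in $P$, the spines are pairwise disjoint and avoid $A$, and the union $H$ has maximum degree at most $\Delta$ and no cycle of length at most $g$. The empty family qualifies. Note that
$$|A\cup V(H)|\leq Krv+ab_0\leq w.$$
If the family has $b_0$ members, then $H$ is the required bundle. Suppose that it has fewer.

Call $z\in R\cap P$ \emph{blocked} if it has degree $\Delta$ in $H$, or if it is within distance $g$ in $H$ of another vertex of $R\cap P$. At most $b_0v/\Delta$ vertices of $P$ have degree $\Delta$ in $H$. At most $Krv\cdot2\Delta^g$ ordered pairs of distinct vertices of $P$ are within distance $g$ in $H$. Hence the expected number of blocked vertices is at most
$$\frac{b_0v}{\Delta K}+\frac{2rv\Delta^g}{K}=\frac{k}{32a^2}+\frac{k}{32a^2}.$$
So the probability that there are at least $k/2$ of them is at most $1/(8a^2)$. By \eqref{good-array}, some outcome $R$ is $(I,k,w)$-rich and has fewer than $k$ vertices that are blocked or lie outside $P$.

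Apply the definition of richness with $W=A\cup V(H)$. Among the $k$ disjoint copies of $T_I$ that it provides, there is one, say $T'$, whose leaves all lie in $P$ and are not blocked. The spine of $T'$ avoids $A\cup V(H)$. Adding $T'$ raises the degree of each of its leaves by one, and its spine vertices have degree at most $v\leq\Delta$. So $H\cup T'$ has maximum degree at most $\Delta$. Since $T'$ is a tree, any new cycle uses edges of both $H$ and $T'$. It therefore contains a path in $H$ between two distinct leaves of $T'$, and this path has length greater than $g$. Thus $T'$ can be added to the family, a contradiction.
\end{proof}

\begin{theorem} \label{regular} {\bf (Main theorem for the regular case)}
There is a constant $c=c(d)\geq1$ with the following property. Let $\lambda\geq a\geq2$ and $g\geq3$ be integers, and let $L\geq1$. Let $G$ be a $\delta$-regular $n$-vertex graph with a $\gamma$-sparse conflict relation, where $\gamma\leq\lambda^{-cg}$. Put
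$$m=\lambda^{cg}\left(1+nL^\beta\delta^{-\beta+c/a}\right).$$
Suppose that $m\leq n$ and that every subgraph of $G$ on at most $m$ vertices has average degree at most $L$. Then $G$ contains a $\lambda$-bundle with girth greater than $g$, maximum degree at most $\lambda^c$ and order at most $m$.
\end{theorem}

\begin{proof}
Define $\Delta$ and $K$ by \eqref{parameters}, and let
$$\Lambda=48a^4\lambda KvL,\qquad k=\ce{n\Lambda^\beta\delta^{-\beta+c_0/a}},\qquad r=uk,\qquad w=2a\lambda Krv.$$
Then $\Lambda=24a^3Lw/r$. By \eqref{ratios},
$$\frac nr\leq\Lambda^{-\beta}\delta^{\beta-c_0/a}\leq\Lambda^{-v/q}\delta^{(v-2)/q},$$
which is the second inequality in \eqref{rich-conditions}.

Since $\lambda\geq a\geq2$, each of $v,u,\Delta$ is at most $\lambda^{O(1)}$, and $K\leq\lambda^{O(g)}$. Here the implied constants depend only on $d$. Hence $r\leq\lambda^{O(g)}(1+nL^\beta\delta^{-\beta+c_0/a})$. So for a sufficiently large $c=c(d)\geq c_0$ we have
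$$\Delta\leq\lambda^c,\qquad rv\leq w\leq m,\qquad16a^2uv^2K\leq\lambda^{cg}\leq\frac1\gamma,\qquad16a^2uv^2Kr\leq m\leq n.$$
The last two inequalities give \eqref{few-repeats}, and hence also the first inequality in \eqref{rich-conditions}. Now apply Lemma \ref{rich} and then Lemma \ref{build}.
\end{proof}

\section{General case}

Chakraborti, Janzer, Methuku and Montgomery \cite{CJMM} proved that, for some absolute constant $C$ and all positive integers $\delta\leq n/2$, every $n$-vertex graph with average degree at least $C\delta\log(n/\delta)$ has a $\delta$-regular subgraph. We use the following immediate consequence.

\begin{lemma}[\cite{CJMM}] \label{regularize}
There is an absolute constant $C_0\geq1$ such that every graph with $n\geq3$ vertices and average degree $D\geq C_0\log n$ has a $\delta$-regular subgraph for some $\delta\geq D/(C_0\log n)$.
\end{lemma}

If the host graph has a small subgraph of much higher density than we need, then a standard greedy argument suffices.

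\begin{lemma} \label{greedy}
Let $h=\ce{4d}$ and $\delta\geq4h^g$. Every $\delta$-regular graph $G$ has a subgraph with average degree at least $d$, girth greater than $g$ and maximum degree at most $h$.
\end{lemma}

\begin{proof}
Let $n=n(G)$, and let $H$ be a maximal spanning subgraph with maximum degree at most $h$ and no cycle of length at most $g$. Suppose that $d(H)<d$. Then fewer than $n/4$ vertices have degree $h$ in $H$, and they meet fewer than $\delta n/4$ edges of $G$. At most $nh^g\leq\delta n/4$ pairs of vertices are within distance $g$ in $H$. So one of the $\delta n/2$ edges of $G$ can be added to $H$, a contradiction.
\end{proof}

\begin{theorem} \label{main} {\bf (Main theorem)}
For every real $d>2$ there is a constant $C=C(d)$ with the following property. Let $a\geq2$ and $g\geq3$ be integers, and let $G$ be a graph with $n\geq3$ vertices and average degree $D\geq a^{Cg}\log n$. Then $G$ has a subgraph $H$ with $d(H)\geq d$, girth greater than $g$, maximum degree at most $a^C$ and
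$$n(H)\leq a^{Cg}\left(1+n(\log n)^{2\beta}D^{-\beta+1/a}\right).$$
\end{theorem}

\begin{proof}
We take $C$ large in terms of $d$. By Lemma \ref{regularize}, $G$ has a $\delta$-regular subgraph $G'$ with $\delta\geq D/(C_0\log n)\geq a^{Cg}/C_0$. Let $n'=n(G')$, let $c$ be as in Theorem \ref{regular}, and put
$$\lambda=\ce{c}a,\qquad L=4C_0\ce{4d}^g\log n,\qquad m=\lambda^{cg}\left(1+n'L^\beta\delta^{-\beta+c/\lambda}\right).$$
Since $c/\lambda\leq1/a$, we have $\delta^{-\beta+c/\lambda}\leq(C_0\log n)^\beta D^{-\beta+1/a}$. So $m$ is at most the stated bound on $n(H)$. Also $\ce{4d}$ and $\lambda^c$ are at most $a^C$.

If $n'\leq m$, apply Lemma \ref{greedy} to $G'$. If $G'$ has a subgraph on at most $m$ vertices with average degree greater than $L$, apply Lemma \ref{regularize} and then Lemma \ref{greedy} to that subgraph. Otherwise, let conflict mean equality, so that $\gamma=1/\delta\leq\lambda^{-cg}$. Apply Theorem \ref{regular} to $G'$, with both of its parameters $a$ and $\lambda$ equal to our $\lambda$. The resulting bundle has average degree at least $d$ by Lemma \ref{bundle-degree}.
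\end{proof}

Two choices of $a$ give the two parts of the answer to Question \ref{main-question}.

\begin{proposition} \label{bounded-order}
For every real $d>2$ and integer $g\geq3$ we have $ex(n,\cF_{d,m,g})=O(n^{2-\frac2d+\e(m)})$, where $\e(m)=O(m^{-1/(Cg)})$ and $C=C(d)$.
\end{proposition}

\begin{proof}
Let $C$ be as in Theorem \ref{main} and $a=\fl{(m/2)^{1/(Cg)}}$. We may assume that $a\geq2$. Since $\beta>1$, we have $(\frac1\beta+\frac2a)(\beta-\frac1a)>1$. So if $n$ is large and $D\geq n^{1/\beta+2/a}$, then Theorem \ref{main} gives a subgraph of order at most $2a^{Cg}\leq m$. As $1/\beta=1-2/d$, we may take $\e(m)=2/a$.
\end{proof}

\begin{proposition} \label{all-densities}
For every real $d>2$ there is a constant $C'$ such that, for all $g,n\geq3$, every $n$-vertex graph with average degree $D\geq2^{C'g}\log n$ has a subgraph $H$ with $d(H)\geq d$, girth greater than $g$ and $n(H)\leq(\log n)^{C'g}(1+nD^{-\beta})$.
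\end{proposition}

\begin{proof}
Let $C'$ be large in terms of $C$ and $d$. Then $\log n\geq2$, since $n>D$. Put $a=\ce{\log n}$, so that $a\leq(\log n)^2$ and $D^{1/a}\leq3$. If $D\geq a^{Cg}\log n$, apply Theorem \ref{main}. Otherwise the claimed bound on $n(H)$ exceeds $n$, and it suffices to apply Theorem \ref{main} with $2$ in place of $a$.
\end{proof}

We may also keep $a$ fixed and let $g$ grow. The girth in the next statement is best possible up to a constant factor, by the Moore bound \cite{AHL}.

\begin{proposition} \label{log-girth}
Let $d>2$ and $0<\e<1$ be fixed, and let $n$ be large. Every $n$-vertex graph with average degree $D\geq n^\e$ has a subgraph $H$ with $d(H)\geq d$, maximum degree $O(1)$, girth $\Omega(\log n)$ and $n(H)\leq n^\e(1+nD^{-\beta})$.
\end{proposition}

\begin{proof}
Apply Theorem \ref{main} with $a=\ce{2/\e}$ and the largest $g$ such that $a^{Cg}\leq n^{\e/4}$.
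\end{proof}

\section{An induced version} \label{induced-section}

In a complete bipartite graph, every induced subgraph of girth greater than four is a forest. So for induced subgraphs we assume that the host graph is $K_{s,s}$-free, for some fixed $s\geq2$. By the K\H{o}v\'ari--S\'os--Tur\'an theorem \cite{KST}, if $X$ and $Y$ are sets of at most $x$ vertices in such a graph, then
\begin{equation} \label{KST-bound}
X\times Y\text{ contains }O_s(x^{2-1/s})\text{ adjacent pairs.}
\end{equation}
We first need a substitute for Lemma \ref{greedy}. It follows from a routine deletion argument.

\begin{lemma} \label{induced-sparsify}
There is a constant $C_1=C_1(d,g,s)\geq1$ such that every $K_{s,s}$-free graph $G$ with $n\geq3$ vertices and average degree at least $C_1(\log n)^{C_1}$ has an induced subgraph with average degree at least $d$ and girth greater than $g$.
\end{lemma}

\begin{proof}
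Implied constants depend only on $d,g,s$. Let $D$ be the largest average degree of a subgraph of $G$. By Lemma \ref{regularize}, $G$ has a $\delta$-regular subgraph with $D/(C_0\log n)\leq\delta\leq D$. Let $U$ be its vertex set and $N=|U|$. At most $N/4$ vertices have degree greater than $4D$ in $G[U]$. Deleting them leaves an induced subgraph $F$ with maximum degree at most $4D$ and at least $\delta N/4$ edges.

Let $3\leq\ell\leq g$. An $\ell$-cycle through a vertex $x$ of $F$ is determined by a path of length $\ell-3$ starting at $x$ and an edge between the neighborhoods of the ends of this path. By \eqref{KST-bound}, $x$ lies on $O(D^{\ell-1-1/s})$ cycles of length $\ell$.

Keep each vertex of $F$ independently with probability $p=16d/\delta$. Then delete every vertex that lies on a surviving cycle of length at most $g$, and let $H$ be the induced subgraph that remains. In expectation, the first step keeps at most $pN$ vertices and at least $p^2\delta N/4=4dpN$ edges. An edge lost in the second step has one end on a surviving short cycle, and its other end is either off or on that cycle. So the expected number of lost edges is at most
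$$\sum_{\ell=3}^g N\cdot O(D^{\ell-1-1/s})\,(4Dp^{\ell+1}+gp^\ell)=O\bigl(pN(Dp)^gD^{-1/s}\bigr).$$
Since $Dp=O(\log n)$, this is at most $dpN$ when $C_1$ is large. Thus $e(H)-d\cdot n(H)$ has positive expectation, and some outcome is as required.
\end{proof}

\begin{theorem} \label{induced} {\bf (Main theorem for induced subgraphs)}
For all reals $d>2$, $0<\e<1$ and integers $g\geq3$, $s\geq2$ there is a constant $C$ with the following property. Every $K_{s,s}$-free graph $G$ with $n\geq C$ vertices and average degree $D\geq(\log n)^C$ has an induced subgraph with average degree at least $d$, girth greater than $g$ and order at most $C+nD^{-\beta+\e}$.
\end{theorem}

\begin{proof}
Let $c$ be as in Theorem \ref{regular}. Put $a=\ce{2c/\e}$, and let $v$ be the order of the corresponding tree $T$. By Lemma \ref{regularize}, $G$ has a $\delta$-regular subgraph $G'$ with $\delta\geq D/(C_0\log n)$. Say that two vertices conflict if they are equal or adjacent in $G$. By \eqref{KST-bound}, this relation on $G'$ is $\gamma$-sparse with $\gamma=O_s(\delta^{-1/s})$. With this relation, every copy of a tree in $G'$ is an induced subgraph of $G$.

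For a constant $B\geq2$ to be chosen, let
$$m_0=1+n\delta^{-\beta+\e/2},\qquad L=(B+\log m_0)^{2C_1},\qquad\theta=\frac1{2Lv},\qquad\lambda=\ce{2a\theta^{-v}}.$$
There is a constant $C_2$, independent of $B$, such that the number $m$ in Theorem \ref{regular}, applied to $G'$, is at most $M=L^{C_2}m_0$. If $B$ is large enough, then $\log M\leq2(B+\log m_0)$ and
\begin{equation} \label{L-large}
L\geq C_1(\log M)^{C_1}.
\end{equation}
Fix such a $B$. Both $L$ and $\lambda$ are bounded by a fixed power of $\log n$. So if $C$ is large, then $\delta>L$ and $\gamma\leq\lambda^{-cg}$. Moreover $M\leq C+nD^{-\beta+\e}$. Indeed, $M$ is bounded if $m_0\leq2$, and otherwise
$$M\leq2L^{C_2}(C_0\log n)^\beta nD^{-\beta+\e/2}\leq nD^{-\beta+\e}.$$

If some set of at most $M$ vertices induces a subgraph of $G$ with average degree greater than $L$, then we are done by \eqref{L-large} and Lemma \ref{induced-sparsify}. Assume that there is no such set. Then $n(G')>M$, because $\delta>L$. By Theorem \ref{regular}, $G'$ contains a $\lambda$-bundle $H$ with girth greater than $g$ and order at most $M$. Suppose that it consists of $b$ copies.

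Let $F$ be the graph formed by the edges of $G[V(H)]$ that are not in $H$. Every subgraph of $F$ has a vertex of degree at most $L$, so we can orient $F$ with all out-degrees at most $L$. Since the copies are induced in $G$, no edge of $F$ has both ends in one copy. Partition $V(H)$ into \emph{pieces}, where each spine is a piece and each leaf is a piece. Select each piece independently with probability $\theta$. Call a copy \emph{good} if all of its pieces are selected and no out-neighbor in $F$ of any of its vertices lies in a selected piece. The first condition involves at most $v$ pieces, and the second involves at most $Lv$ other pieces. So a copy is good with probability at least $\theta^v(1-\theta Lv)=\theta^v/2\geq a/\lambda$.

Fix an outcome with at least $ab/\lambda$ good copies, and let $H'$ be their union. They have at most $b/\lambda$ leaves altogether, so $H'$ is an $a$-bundle and $d(H')\geq d$ by Lemma \ref{bundle-degree}. As a subgraph of $H$, it has girth greater than $g$ and order at most $M$. Every vertex of $H'$ lies in a selected piece and in a good copy, so no edge of $F$ has both ends in $V(H')$. An edge of $H$ with both ends in $V(H')$ meets the spine of its own copy, which must then be good. Hence $H'$ is an induced subgraph of $G$.
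\end{proof}

In particular, for every $\e>0$ and all large $n$, a $K_{s,s}$-free graph with $n$ vertices and at least $n^{2-2/d+\e}$ edges has an induced subgraph of bounded order with average degree at least $d$ and girth greater than $g$.

\section{Concluding remarks}

A bundle is far from regular. Its spine vertices have degree about $d/2+1$, and its few leaves have large degree on average. The main problem that we leave open is to combine our results with those of \cite{HJJS,J-blowup,J-three,JN}.

\begin{problem}
Let $d,g\geq3$ be integers and $\e>0$. Decide whether $n^{2-2/d+\e}$ edges force a subgraph of bounded order and girth greater than $g$ that has minimum degree at least $d$, or that is $d$-regular.
\end{problem}

Our argument does not extend to this setting. In place of $T$ one would need a graph with many cycles. A vertex recovered in the proof of Lemma \ref{rich} could then have several neighbors in one unrecovered component, and such a vertex could not be replaced by a pool of independent samples.

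The interval $I$ in Lemma \ref{rich} depends on the host graph. For this reason Proposition \ref{bounded-order} concerns a family of graphs.

\begin{question}
For every real $d>2$, every $g$ and every $\e>0$, is there a single graph $H$ with $d(H)\geq d$ and girth greater than $g$ such that $ex(n,H)=O(n^{2-\frac2d+\e})$?
\end{question}

Finally, we do not know the best possible $\e(m)$ in Proposition \ref{bounded-order}. The Erd\H{o}s--R\'enyi bound shows that it is $\Omega(1/m)$, while our upper bound decays more slowly as $g$ grows.

\end{document}
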